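\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sign}{sign}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1}}

\title{Braid groups and mapping class groups of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study homomorphisms from the braid group to the mapping class group of a surface $S$, with no bound on the genus. A non-elementary homomorphism has a characteristic number $\tau$, a normalized signature. We prove that if $|\tau|>8$, then the homomorphism is obtained by lifting braids to a branched cover of the sphere of degree at most $2|\chi(S)/\tau|$, and that all but a fraction $2/|\tau|$ of the ramification lies over the strands and infinity. We also show that branched covers alone do not account for all irreducible homomorphisms. The mapping class group of the sphere with ten punctures has an injective, irreducible homomorphism to another mapping class group which is not induced by a branched cover on any subgroup of finite index.
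\end{abstract}

\maketitle

\section{Introduction}

Let $\Conf_n(\C)$ be the space of $n$-element subsets of the plane. Its fundamental group is the \emph{braid group} $B_n$, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. Let $S$ be the complement of a finite set $P$ in a closed oriented surface $\overline S$ of genus $g$, and assume that
\[
\chi:=2g-2+|P|>0.
\]
We allow the \emph{mapping class group} $\Mod(S)$ to permute $P$.

To describe the homomorphisms $B_n\to\Mod(S)$ is to describe the $S$-bundles over $\Conf_n(\C)$. Castel \cite{Castel} and Chen--Mukherjea \cite{CM} did this for the pure mapping class group when $g$ is less than about $n$. In larger genus, branched covers of the sphere give many further examples. The expectation, due to Mirzakhani and restated in \cite{CM}, is that injective homomorphisms between mapping class groups come from operations on surfaces such as embeddings and covers. In this paper we place no bound on $S$. We prove a rigidity theorem in the expected direction, and we construct an injective homomorphism which comes from neither an embedding nor a cover.

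We call a homomorphism to $\Mod(S)$ \emph{non-elementary} if its image contains two independent pseudo-Anosov elements. Equivalently, the image preserves no multicurve and is not virtually cyclic \cite{MP}.

We now describe the covering construction. Let $X\subset S^2$ be a set of $N$ points, and let $p:\overline S\to S^2$ be a branched cover, of either orientation, with local degree $e_y$ at $y$. Set $\nu(y)=e_y-1$ for $y\notin P$ and $\nu(y)=e_y$ for $y\in P$. The total ramification is $\sum\nu(y)=\chi+2\deg p$. We define the \emph{stray ramification} of $p$ by
\[
r(p)=\sum_{p(y)\notin X}\nu(y).
\]
Let $\Gamma$ be a subgroup of $\Mod(S^2-X)$, or the group $B_n$, in which case $X$ consists of the $n$ strands and $\infty$. A homomorphism $\rho:\Gamma\to\Mod(S)$ is \emph{carried by $p$} if for every $\beta\in\Gamma$ there are representatives $f$ of $\beta$ and $\tilde f$ of $\rho(\beta)$ with $p\circ\tilde f=f\circ p$. If also $r(p)=0$, then $\rho$ is \emph{induced by a branched cover}. This is the classical construction.

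We next describe the characteristic number. Let $N=n+1$ points move in the plane as $x_j(t)=a_j+tc_j$, with $t\in\C\cup\{\infty\}$ and with $a_j,c_j$ general. This maps a sphere with $\binom N2$ punctures to the moduli space $\M_{0,N}$. A non-elementary $\rho:B_n\to\Mod(S)$ has finite image on the center, so it defines an $S$-bundle over a finite cover of this punctured sphere, say of degree $m$. By Proposition \ref{prop:hol}, for a suitable cover the bundle completes to a Lefschetz fibration $W$, with the punctures as sections. Let $\delta$ be the signed number of critical points. We define
\[
\tau(\rho)=\frac{3\sign(W)+2\delta-P^2}{m\chi}.
\]
In this paper, we prove the following two results.

\begin{theorem}\label{main1}
Let $n\ge6$, and let $\rho:B_n\to\Mod(S)$ be non-elementary with $|\tau(\rho)|>8$. Then $\rho$ is carried by a branched cover $p:\overline S\to S^2$ such that
\[
\deg p+r(p)\le\frac{2\chi}{|\tau(\rho)|}.
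\]
\end{theorem}

\begin{theorem}\label{main2}
There exist
\begin{enumerate}
\item an injective non-elementary homomorphism $\Mod(S_{0,10})\to\Mod(S)$, and
\item a non-elementary homomorphism $B_9\to\Mod(S')$ with central kernel and $S'$ closed,
\end{enumerate}
neither of which is induced by a branched cover on any subgroup of finite index. Both are monodromies of holomorphic families of curves.
\end{theorem}

\p{Three remarks about Theorems \ref{main1} and \ref{main2}.}
\begin{itemize}
\item The constant $8$ depends on neither $n$ nor $S$, while $\tau$ grows with $n$ in the classical examples. If $S$ is closed and $\rho$ is induced by a regular branched cover, then $|\tau(\rho)|\ge(n-2)/2$ by Lemma \ref{lem:cover}. For $n\ge19$ the hypothesis thus holds for the standard and superelliptic representations, and for regular covers with any deck group.
\item We prove Theorem \ref{main1} for holomorphic families over all finite covers of $\M_{0,N}$. There the map $p$ is holomorphic on the general fiber and is unique; see Theorem \ref{thm:alg}.
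\item The homomorphisms in Theorem \ref{main2} are carried by covers with stray ramification which cannot be removed, so a classification valid for all $n$ and $S$ must allow for it. They also give maps for the problem of describing all holomorphic maps between moduli spaces \cite[Question 4.5]{Farb}, \cite{DHMS} which are not covering constructions. Theorem \ref{main2} says nothing about source surfaces of positive genus.
\end{itemize}

The hypothesis of Theorem \ref{main1} can often be checked on one generator. By Proposition \ref{prop:hol}, some power $\rho(\sigma_1)^k$ is a multitwist $\prod T_{c_i}^{k_i}$. Let $w(\rho)=\sum|k_i|/k$.

\begin{corollary}\label{maincor}
Let $n\ge6$, let $S$ be closed of genus $g$, and let $\rho:B_n\to\Mod(S)$ be non-elementary. If $n(n-1)w(\rho)>32g+16$, then $\rho$ is carried by a branched cover $p$ with
\[
\deg p+r(p)<\frac{16g^2}{n(n-1)w(\rho)}.
\]
\end{corollary}

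\p{Prior results.}
Castel \cite{Castel} treats $g\le n/2$. Chen--Mukherjea \cite{CM} treat $g\le2\lfloor n/2\rfloor-3$ for $n\ge26$. De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} classify the irreducible homomorphisms $B_n\to B_m$ for $n\ge5$ and all $m$. For source surfaces of higher genus, Aramayona--Souto \cite{AS} work in a linear range of target genus, and De Pool \cite{DP} and De Pool--Souto \cite{DPS} work in an exponential range. With no bound on the target, Benirschke--Serv\'an \cite{BS} show that isometric embeddings of Teichm\"uller spaces of dimension at least two are covering constructions. The injections of Aramayona--Leininger--Souto \cite{ALS} are built from covers.

\p{Comparison of methods.}
The proofs in \cite{Castel} and \cite{CM} study how $B_n$ permutes canonical reduction systems. A bound on the genus is what makes these permutation actions manageable. We do not use reduction systems. We make the surface bundle holomorphic, and we find the map to the sphere by lifting vector fields from the base.

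\p{Key ingredients of our proof.}
When $\tau$ is large, Bogomolov's instability theorem shows that the vector field $\sum x_j^3\partial_j$ lifts to the total space with few poles. This use of instability follows Reider \cite{Reider}. Deformations with few poles are studied, under the name of supporting divisors, in \cite{GA}. Lifts with few poles must satisfy the same bracket relations as the fields below them, and these relations produce the function $p$.

Theorem \ref{main2} rests on a totally geodesic divisor in a Deligne--Mostow ball quotient. It is a boundary stratum of the divisor of discriminants of rational elliptic surfaces, studied by Heckman--Looijenga \cite{HL} and Vakil \cite{Vakil}. We observe that it gives an unramified multisection of a family of branched covers, not lying over the branch points.

\p{The bound on $\tau$.}
We do not obtain a complete classification. Theorem \ref{main1} gives no information when $|\tau|\le8$. When $|\tau|>8$, we do not know whether $r(p)$ can be positive. The examples of Theorem \ref{main2} do not decide this, since they are built on a family with $\tau$ close to $5$.

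\p{Outline of the paper.}
Section 2 computes $\tau$ for algebraic families, and Section 3 passes from homomorphisms to such families. Section 4 outlines the proof of Theorem \ref{main1}, which occupies Sections 5, 6 and 7. Theorem \ref{main2} is proved in Section 8, using only Section 2. Corollary \ref{maincor} is proved in Section 9.

\section{Families of curves and the number $\tau$}

In this section, we express $\tau$ as an intersection number and estimate it for families of covers. Let $N\ge5$, and let $M\to\M_{0,N}$ be a connected finite unramified cover. A \emph{family} is a smooth projective morphism $\Y\to M$ whose fibers are connected curves, together with a divisor $P\subset\Y$ which is finite and unramified over $M$. We write $\X\to M$ for the universal curve of genus zero, with marked points $X=\{x_1,\dots,x_N\}$.

\subsection{The test surface}
Let $\Pi\subset\C^N$ be a general linear plane. A nonzero vector of $\Pi$ has at most one pair of equal coordinates, so we get a morphism $\PP^1=\PP(\Pi)\to\overline\M_{0,N}$. After a base change $C\to\PP^1$ of degree $m$, the family has a semistable model $W\to C$, with $W$ smooth and $P$ a union of disjoint sections. The class $K=\omega_{W/C}(P)$ is nef \cite{Keel} and has degree $\chi$ on fibers. The signature theorem and adjunction give
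\[
K^2=3\sign(W)+2\delta-P^2=m\chi\tau.
\]
Thus $\tau$ is independent of the base change and is nonnegative. Reversing the orientation of the fibers changes the sign of $\tau$.

A point of the geometric generic fiber becomes a section $y$ of $W$ after a further base change. Its \emph{height} is $K\cdot y/m$.

\begin{lemma}\label{lem:hodge}
If a divisor $Z$ on $W$ has degree $z$ on fibers, then
\begin{equation}\label{eq:hodge}
Z^2\le\frac{2z}{\chi}\,K\cdot Z-\frac{m\tau z^2}{\chi}.
\end{equation}
If $P=\emptyset$ and $\tau>2$, then at most $\chi/(\tau-2)$ points have height at most $1$.
\end{lemma}

\begin{proof}
The class $\chi Z-zK$ has degree zero on fibers, so its square is nonpositive by the Hodge index theorem. This is \eqref{eq:hodge}. If $Z$ is a sum of $z$ distinct sections of height at most $1$, then adjunction gives $Z^2\ge-K\cdot Z\ge-mz$. Now \eqref{eq:hodge} gives $z(\tau-2)\le\chi$.
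\end{proof}

We also use the logarithmic ramification formula, in the following form. Let $q:\Y'\to\Y$ be a morphism of families which is finite on fibers, with $q^{-1}(P)\subset P'$. Then $K'-q^*K$ is effective on a common resolution of the test surfaces. In particular, $q$ does not increase the height of a point outside $P'$ at which it is unramified, and $\tau(\Y)>0$ implies $\tau(\Y')>0$.

\subsection{Covering families}
A \emph{covering family} is a family with a morphism $p:\Y\to\X$ over $M$ which is finite and has $r(p)=0$ on every fiber.

\begin{lemma}\label{lem:cover}
Let $p$ define a covering family of degree $d$, and let $R=p^{-1}(X)-P$ on one fiber.
\begin{enumerate}
\item[(a)] We have $\chi=(N-2)d-|R|$ and
\[
\chi\tau\ge\frac{N(N-3)}2\,d-(N-2)\sum_{y\in R}\frac1{e_y}.
\]
In particular, if $e_y\ge2$ for all $y\in R$, then $\tau\ge(N-2)/2$.
\item[(b)] The $d$ points of $p^{-1}(\infty)$ have height at most $1$.
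\end{enumerate}
\end{lemma}

Here $\infty$ refers to the coordinate in which $\Pi\subset\C^N$. It is an unmarked point of the sphere.

\begin{proof}
The test surface of $\X$ over $\PP^1$ is the Hirzebruch surface $\mathbb F_1$ blown up at the $\binom N2$ crossings of the sections $x_j$. The section $\infty$ has square $-1$. With $f$ the fiber class and $E_{ij}$ the exceptional curves,
\[
K_\X=(N-2)\infty+(N-1)f-\sum E_{ij}.
\]
Hence $K_\X^2=N(N-3)/2$, $K_\X\cdot\infty=1$ and $x_j^2=2-N$.

Mark all of $p^{-1}(X)$, and let $K^+$ be the corresponding class. After base change, $p$ extends to an admissible cover \cite{HM}, so $K^+=p^*K_\X$. A section $y$ over $x_j$ has $K^+\cdot y=0$ and $y^2=-m(N-2)/e_y$. When we forget $R$, we have $K^+-R=K+E$, where $E$ is contracted in $W$. Therefore
\[
K^2\ge(K^+-R)^2=md\,K_\X^2+R^2,
\]
which is the inequality in (a). The last claim in (a) follows from $N(N-3)\ge(N-2)^2$. For (b), a point over $\infty$ has height $1$ for $K^+$, and forgetting $R$ does not increase it.
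\end{proof}

Forgetting one of the $N$ points takes a general plane $\Pi$ to a general plane. So in applying the lemma we may discard any point of $X$ over which nothing is ramified or marked. This gives the first remark after Theorem \ref{main2}.

\section{From homomorphisms to holomorphic families}

The goal of this section is the following proposition. It is an application of the theory of harmonic maps, in the manner of Siu \cite{Siu} and Carlson--Toledo \cite{CT}. Let $\T$ be the Teichm\"uller space of $S$.

\begin{proposition}\label{prop:hol}
Let $n\ge6$ and let $\rho:B_n\to\Mod(S)$ be non-elementary. After possibly reversing the orientation of $S$, there is a holomorphic $\rho$-equivariant map $\T_{0,n+1}\to\T$. It defines a family over a finite cover of $\M_{0,n+1}$, and $\rho$ sends Dehn twists to roots of multitwists.
\end{proposition}

We use the following theorem, in which $\overline\T$ is the Weil--Petersson completion.

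\begin{theorem}[Daskalopoulos--Mese]\label{thm:DM}
Let $B$ be a smooth quasi-projective variety and let $\rho:\pi_1(B)\to\Mod(S)$ be non-elementary. There is a unique $\rho$-equivariant pluriharmonic map $\widetilde B\to\overline\T$ of sub-logarithmic growth. Its image lies in $\T$.
\end{theorem}

Existence and uniqueness are \cite[Theorem 5]{DM2}, since non-elementary homomorphisms are proper \cite{DW}. A pluriharmonic map to $\overline\T$ lies in a single stratum, by the local regularity argument in the proof of \cite[Theorem 1.2]{DM1}. That stratum is invariant, so it is $\T$. The preprint \cite{DM2} is used only here. Theorems \ref{main2} and \ref{thm:alg} do not depend on it.

\begin{proof}[Proof of Proposition \ref{prop:hol}]
Apply Theorem \ref{thm:DM} to $\Conf_n(\C)$. By uniqueness, the map is invariant under the universal cover of the affine group. It therefore descends to a real analytic pluriharmonic map $u:\T_{0,n+1}\to\T$.

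Pluriharmonicity says that $\nabla_{\bar j}\partial_iu=0$. So the curvature tensor satisfies $\mathrm{R}(\bar v,\bar v')v=0$ for all $v,v'$ in the image of $\partial u$, a subspace of $T\T\otimes\C$. The Weil--Petersson curvature is strongly negative \cite{Schumacher}, so the $(1,1)$-part of $v\wedge v'$ vanishes. Hence this subspace has dimension at most one, or lies in $T^{1,0}$, or lies in $T^{0,1}$. By analyticity, $u$ is holomorphic, or antiholomorphic, or $\partial u$ has rank at most one everywhere. Assume the last.

Let $G_0=\{\beta\in B_n\mid\rho(\beta)\circ u=u\}$. This is a normal subgroup, and $\rho(G_0)$ is finite. We will show that $G_0$ contains the commutator subgroup $B_n'$, contradicting the assumption that $\rho$ is non-elementary.

Near a point $x$, write $u(z)=\hat u(z,\bar z)$, with $\hat u$ a holomorphic map to a complexification of $\T$. Set $h_x(z)=\hat u(z,\bar x)$. In coordinates, the pluriharmonic equation reads
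\begin{equation}\label{eq:ph}
\partial_{z_i}\partial_{w_j}\hat u+\Gamma(\hat u)(\partial_{z_i}\hat u,\partial_{w_j}\hat u)=0.
\end{equation}
It determines the mixed Taylor coefficients of $\hat u$ from the pure ones, so $h_x$ determines $u$. In particular $h_x$ is nonconstant, and any $\beta$ for which $\rho(\beta)\circ h_x=h_x$ lies in $G_0$. The germ $h_x$ has rank at most one, so its image is an irreducible germ of a curve $\gamma_x$. Indeed, let $\gamma_x$ be the image of a line on which $h_x$ is nonconstant. The constant rank theorem and the identity theorem show that $\gamma_x$ contains the whole image.

Let $\Delta\in B_n$ be the half twist of the whole disk, so that $\Delta\sigma_i\Delta^{-1}=\sigma_{n-i}$. Its fixed set $F\subset\T_{0,n+1}$ is a connected complex submanifold. There are two cases.

Suppose that $u|_F$ is nonconstant. Choose $x\in F$ with $\partial(u|_F)\ne0$ at $x$. Then $\gamma_x=h_x(F)$, which $\rho(\Delta)$ fixes pointwise. So $\Delta\in G_0$, and hence $\sigma_1\sigma_{n-1}^{-1}\in G_0$. This element normally generates $B_n'$.

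Suppose that $u|_F$ is constant. For $\xi$ tangent to $F$ at $x$, the function $z\mapsto\partial_{\bar\xi}\hat u(z,\bar x)$ vanishes at $x$ and satisfies a linear system by \eqref{eq:ph}. So it vanishes identically. Thus $h_x$ is locally independent of $x\in F$, and $\gamma_x$ is independent of $x\in F$. The centralizer of $\Delta$ therefore acts on $\gamma_x$ through a finite group. This group is cyclic, since it acts faithfully on the normalization of $\gamma_x$. The centralizer contains $\sigma_1\sigma_{n-1}$ and $\sigma_2\sigma_{n-2}$, so these commute modulo $G_0$. They satisfy the braid relation, so they are equal modulo $G_0$. Then $\sigma_2^{-1}\sigma_1\equiv\sigma_{n-2}\sigma_{n-1}^{-1}$ commutes with $\sigma_1$. It follows that $\sigma_1\equiv\sigma_2$, and $B_n'\subset G_0$.

Thus $u$ is holomorphic for one orientation of $S$. A finite index subgroup of the pure braid group has torsion-free image fixing the punctures. This gives a holomorphic map from a finite cover of $\M_{0,n+1}$ to a fine moduli space of curves. Such a map is algebraic, by Borel's theorem (see \cite{JK}). The claim about twists follows from semistable reduction.
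\end{proof}

\section{Outline of the proof}

We deduce Theorem \ref{main1} from the following statement about families.

\begin{theorem}\label{thm:alg}
Let $N\ge5$, let $M\to\M_{0,N}$ be a connected finite unramified cover, and let $\Y\to M$ be a family with $\tau>8$. There is a unique rational map $p:\Y\dashrightarrow\X$ over $M$ which on the general fiber is nonconstant and satisfies $\deg p+r(p)\le2\chi/\tau$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main1}, assuming Theorem \ref{thm:alg}]
By Proposition \ref{prop:hol}, we obtain a family over a Galois cover $M$ of $\M_{0,n+1}/\Sigma_n$, on which $B_n$ acts. By uniqueness, the map $p$ is $B_n$-equivariant. It therefore gives a rational function on the family over $\Conf_n(\C)$ with monodromy $\rho$. Over a dense Zariski open subset of $\Conf_n(\C)$, this function is a locally trivial family of branched covers. Every braid is represented by a loop in this subset, so $\rho$ is carried by $p$.
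\end{proof}

The proof of Theorem \ref{thm:alg} uses the vector fields
\[
L_k=\sum_jx_j^k\partial_j,\qquad [L_k,L_l]=(l-k)L_{k+l-1},
\]
on $\C^N$. The fields $L_0,L_1,L_2$ generate the M\"obius group. In Section 5, we show that $L_0,\dots,L_3$ and all the $\partial_j$ have unique lifts $\tilde L_k,\tilde\partial_j$ with few poles. We then form the vertical vector field $D_0=\tilde L_0-\sum\tilde\partial_j$. For a covering family, $D_0$ is $\partial/\partial p$. There are two cases:
\begin{enumerate}
\item $D_0=0$;
\item $D_0\neq0$.
\end{enumerate}
In Section 6, we show that the first case cannot occur. In Section 7, we construct $p$ in the second case and prove uniqueness. Because of uniqueness, we may replace $M$ by a finite Galois cover when we prove existence.

\section{Lifting vector fields}

\subsection{The setup}
We may assume that $P$ is a union of sections and that the monodromy is trivial on homology modulo $3$. Let $\M^+\subset\overline\M_{0,N}$ be the open set where at most one pair of points has collided, and let $M^+$ be its normalization in $M$. This is smooth, with smooth boundary divisor. Delete a suitable closed subset of codimension two from $\M^+$, lying in the boundary. Then the family extends to a semistable family $\Y^+\to M^+$ with smooth total space. There is an exact sequence of vector bundles on $\Y^+$,
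\begin{equation}\label{eq:tan}
0\to K^{-1}\to T^{\log}_{\Y^+}\to T^{\log}_{M^+}\to0,
\end{equation}
where the vector fields are logarithmic along the boundary and along $P$.

Let $V\subset\C^N$ be the set of vectors with at most one pair of equal coordinates whose image lies in $\M^+$. Its complement has codimension two. The map $V\to\M^+$ is smooth, and its fibers are open subsets of $\mathrm{PGL}_2(\C)$. Set
\[
U=V\times_{\M^+}M^+,\qquad \ZZ=V\times_{\M^+}\Y^+,
\]
and let $U^\circ\subset U$ be the preimage of $M$. The fields $L_k$ lift to $U$, and $L_0,\dots,L_{N-1}$ is a basis of $T^{\log}_U$ by the Vandermonde determinant. The fields $L_0,L_1,L_2$ have regular lifts $\tilde L_0,\tilde L_1,\tilde L_2$ to $\ZZ$, which span the tangent spaces of the fibers of $\ZZ\to\Y^+$.

A \emph{lift} of a tangent vector at $u\in U^\circ$ is a rational section of $T^{\log}_\ZZ$ along the fiber over $u$ which projects to that vector. The lift is \emph{small} if its polar divisor has degree at most
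\[
z_0=\lfloor2\chi/\tau\rfloor.
\]
Since $\tau>8$, we have $4z_0<\chi$. A vertical vector field is a section of $K^{-1}$, which has degree $-\chi$. This gives the following.

\begin{fact}\label{fact:van}
A rational vertical vector field with at most $4z_0$ poles on the general fiber is zero. In particular, small lifts are unique.
\end{fact}

\subsection{Small lifts exist}
A general plane $\Pi$ satisfies $\Pi-\{0\}\subset V$ and is transverse to the hyperplanes $x_i=x_j$. We take $C=\PP(\Pi)\times_{\M^+}M^+$ and $W=C\times_{M^+}\Y^+$. Both are smooth, and they are connected by Zariski's theorem on line sections. Let $f$ be the pullback of $\OO_{\PP^1}(1)$ to $W$, which is numerically $m$ fibers. The field $L_3$ has weight two under scaling, so it defines a map $\OO(-2f)\to T^{\log}_{M^+}$ over $W$. Pulling back \eqref{eq:tan} and tensoring by $K$, we get an extension
\[
0\to\OO\to E\to L\to0,\qquad L=K-2f.
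\]
A lift of $L_3$ over $C$ with polar divisor $Z$ is the same as a saturated line subsheaf $L(-Z)\subset E$ mapping nontrivially to $L$.

\begin{proposition}\label{prop:bog}
For general $\Pi$, the field $L_3$ has a lift over $C$ whose polar divisor $Z\subset W$ has degree at most $z_0$ on fibers. Moreover, $K-Z$ is big.
\end{proposition}

\begin{proof}
We have $c_2(E)=0$ and $c_1(E)^2=L^2=m\chi(\tau-4)>0$. By Bogomolov's theorem \cite{Bog}, there is an exact sequence
\[
0\to A\to E\to B\otimes I\to0,
\]
where $A,B$ are line bundles, $I$ is an ideal of finite colength, and $A-B$ has positive square and positive degree on every ample class. In particular $(A-B)\cdot f>0$. Since $A+B=L$, we get $A\cdot f>0$, so $A$ does not map into $\OO$. Thus $A=L-Z$ and $B=Z$, with $Z$ effective.

Let $z$ be the degree of $Z$ on fibers. The inequality $(A-B)\cdot f>0$ says that $2z<\chi$. The equation $c_2(E)=0$ gives $(L-Z)\cdot Z\le0$, that is, $K\cdot Z-2mz\le Z^2$. Combining this with \eqref{eq:hodge} and the nefness of $K$, we obtain
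\[
\frac{m\tau z^2}{\chi}\le2mz-\Big(1-\frac{2z}{\chi}\Big)K\cdot Z\le2mz.
\]
So $z\le z_0$. Finally, $L$ and $A-B$ both lie in the positive cone, so their sum $2A$ is big. Hence $K-Z=A+2f$ is big.
\end{proof}

\begin{lemma}\label{lem:small}
There are rational vector fields $\tilde L_3,\tilde\partial_1,\dots,\tilde\partial_N$ on $\ZZ$ which restrict on the general fiber to small lifts of $L_3,\partial_1,\dots,\partial_N$.
\end{lemma}

\begin{proof}
A tangent vector $v$ at $u\in U^\circ$ defines an extension $0\to K^{-1}\to E_v\to\OO\to0$ on the fiber. It has a small lift if and only if $H^0(E_v(Z))\ne0$ for some effective divisor $Z$ of degree $z_0$. By semicontinuity and the properness of symmetric powers, such vectors form a closed algebraic cone in $TU^\circ$. Membership in this cone depends only on the image of $v$ in $TM$.

By Proposition \ref{prop:bog}, the cone contains $L_3$ at a dense set of points, and hence at every point. The M\"obius transformation $s\mapsto1/(s-a)$ takes the vector $\sum_j\partial_j/(x_j-a)$ to $-L_3$. So this vector lies in the cone for every $a\notin X$. Multiplying by $x_i-a$ and letting $a\to x_i$, we see that $\partial_i$ lies in the cone.

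Each of the given fields thus has a small lift over the geometric generic point of $U$. The lift is unique, so it is defined over the function field of $U$.
\end{proof}

\subsection{Brackets of small lifts}
If two rational vector fields have polar divisors $Z_1$ and $Z_2$, then the polar divisor of their bracket is at most $2Z_1+2Z_2$. Applying Fact \ref{fact:van} to the difference of the two sides, we obtain
\begin{equation}\label{eq:br}
[\tilde\partial_i,\tilde\partial_j]=0,\qquad
[\tilde\partial_j,\tilde L_l]=l\,x_j^{l-1}\tilde\partial_j,\qquad
[\tilde L_k,\tilde L_l]=(l-k)\tilde L_{k+l-1},
\end{equation}
for $k\in\{0,1\}$ and $0\le l\le3$.

For a vector field $v=\sum v_j\partial_j$ on $U$, set $\nabla v=\sum v_j\tilde\partial_j$. By the first identity, $\nabla$ preserves brackets. Define vertical vector fields
\[
D_l=\tilde L_l-\nabla L_l\qquad(0\le l\le3).
\]
By the second identity, $D_l$ commutes with every $\tilde\partial_j$. Since $D_l$ kills the functions $x_j$, it also commutes with every $\nabla L_k$. The third identity now gives
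\begin{equation}\label{eq:D}
[D_0,D_l]=l\,D_{l-1},\qquad[D_1,D_l]=(l-1)D_l.
\end{equation}

\section{Case (1): $D_0=0$}

In this section, we rule out the first case. The idea is that the family would then carry a foliation with big conormal bundle.

\begin{proposition}\label{prop:nonzero}
The vector field $D_0$ is not zero.
\end{proposition}

\begin{proof}
Suppose that $D_0=0$. By \eqref{eq:D}, we get $D_1=0$ and then $D_2=D_3=0$. So $\nabla L_l=\tilde L_l$ for $l\le3$. The image of $\nabla$ is an integrable distribution containing the tangent spaces to the fibers of $\ZZ\to\Y^+$, and these fibers are connected. Hence $\nabla$ is pulled back from a rational splitting $\overline\nabla$ of \eqref{eq:tan}. Let $\mathcal D\subset\Y^+$ be the polar divisor of $\overline\nabla$, including any vertical components.

We claim that the polar divisor of $\tilde L_3$ is exactly the pullback of $\mathcal D$. It is certainly no larger. The regular field $\tilde L_2$ is tangent to each component of this pullback, so taking the bracket with $\tilde L_2$ does not increase the order of a pole. For $k\ge3$ we have
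\[
\nabla L_{k+1}=\frac1{k-2}\,[\tilde L_2,\nabla L_k].
\]
Thus no $\nabla L_k$ has a pole of higher order than $\tilde L_3$. Since the $L_k$ span $T^{\log}_U$, the claim follows.

Now restrict to a general $\Pi$. By uniqueness of small lifts, the divisor $Z$ of Proposition \ref{prop:bog} is $\mathcal D|_W$. Applying $\overline\nabla$ to the logarithmic tangent bundle of $C$ gives a rational splitting of
\[
0\to K^{-1}\to T_W^{\log}\to T_C^{\log}\to0
\]
with poles bounded by $Z$. Dually, we get an inclusion $K(-Z)\subset\Omega^1_W(\log)$. The Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} says that no line subsheaf of $\Omega_W^1(\log)$ is big. This contradicts Proposition \ref{prop:bog}.
\end{proof}

\section{Case (2): $D_0\ne0$}

In this section, we finish the proof of Theorem \ref{thm:alg}. Over $U^\circ$ the family $\X$ is the trivial bundle with fiber $\PP^1$. A rational map $\Y\dashrightarrow\X$ over $M$ is therefore the same as a rational function $p$ on $\ZZ$ such that $\tilde L_kp=p^k$ for $k=0,1,2$.

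\begin{lemma}\label{lem:poles}
Let $p:\Y\dashrightarrow\X$ be nonconstant on the general fiber, and let $L_3^p$ be the lift of $L_3$ with $L_3^p(p)=p^3$. On the general fiber, the polar divisor of $L_3^p$ is
\[
p^{-1}(\infty)+\sum_{p(y)\notin X}\nu(y)\,y.
\]
In particular, it has degree $\deg p+r(p)$.
\end{lemma}

\begin{proof}
Since $\infty$ is a general point of the sphere, the poles of $p$ are simple and are not in $P$. At such a point $1/p$ is a coordinate on the fiber, and $L_3^p(1/p)=-p$ has a simple pole. At any other point with $\nu(y)=0$, the function $p$ is a coordinate and $L_3^p$ is regular.

Let $\nu(y)>0$. Choose local coordinates $(x,s)$ in which $p=b(x)+s^e$ and the ramified or marked section through $y$ is $s=0$. Then
\[
L_3^p(s)=\frac{p^3-L_3b}{e\,s^{e-1}}.
\]
As a logarithmic field, this is regular if $L_3b=b^3$ and has a pole of order $\nu(y)$ otherwise.

It remains to show that $L_3b=b^3$ if and only if $b$ is one of the $x_j$. One direction is clear. For the other, note that $L_kb=b^k$ for $k\le2$, since $p$ is defined over $M$. The polynomial vector fields $\varphi(s)\partial_s$ satisfying $\sum\varphi(x_j)\partial_jb=\varphi(b)$ form a Lie algebra. If it contains $s^k\partial_s$ for $k\le3$, then it contains every polynomial field. At a given point $x$, take $\varphi(s)=\prod(s-x_j)$. We get $\varphi(b(x))=0$, so $b(x)\in X$.
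\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
By Proposition \ref{prop:nonzero}, we can write $D_l=p_lD_0$ for rational functions $p_l$ on $\ZZ$. Set $p=p_1$. The first identity of \eqref{eq:D} gives $D_0p_l=l\,p_{l-1}$. In particular $D_0p=1$, so $p$ is nonconstant on fibers. The second identity gives
\[
l\,p\,p_{l-1}-p_l=(l-1)p_l.
\]
Hence $p_l=p^l$ for $l\le3$. Since $\tilde\partial_j$ commutes with $D_0$ and $D_1$, we have $\tilde\partial_jp=0$. Therefore
\[
\tilde L_lp=D_lp=p^l\qquad(0\le l\le3).
\]
The equations for $l\le2$ say that $p$ is a rational map $\Y\dashrightarrow\X$. The equation for $l=3$ says that $L_3^p=\tilde L_3$ is small. By Lemma \ref{lem:poles}, we have $\deg p+r(p)\le z_0$.

Let $p'$ be another map satisfying this bound. Then $L_3^{p'}$ is small, so it equals $L_3^p$. Compare their polar divisors as $u$ varies in a fiber of $U\to M$. The stray points stay fixed, while $\infty$ ranges over the general points $a$ of the sphere. So $p^{-1}(a)=p'^{-1}(a)$ for general $a$, and $p=p'$.
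\end{proof}

\section{A homomorphism which is not induced by a cover}

In this section, we prove Theorem \ref{main2}. We first build a covering family over $\M=\M_{0,10}$. We then find an unramified multisection which does not lie over the ten points, and we check injectivity. Lastly, we show that the family has no second covering structure.

\subsection{The covering family}
Let $\X\to\M$ be the universal curve, and let $\X^\circ=\M_{0,11}$ be the complement of its ten sections. To a point $(x,b)\in\X^\circ$ we attach the smooth projective curve
\[
Z_{x,b}:\quad w^6=(z-b)^2\prod_{j=1}^{10}(z-x_j).
\]
Let $\zeta=e^{\pi i/3}$. The automorphism $w\mapsto\zeta w$ multiplies the holomorphic form $\omega=dz/w$ by $\zeta^{-1}$. Let $\Lambda\subset H^1(Z_{x,b};\Z[\zeta])$ be the lattice on which it acts by $\zeta^{-1}$. The following is the theory of Deligne--Mostow \cite{DMo} and Mostow \cite{Mostow}, for the weight $1/3$ at $b$ and the weight $1/6$ at each $x_j$.

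\begin{fact}\label{fact:DM}\
\begin{enumerate}
\item[(a)] The lattice $\Lambda$ has rank $9$ and a $\Z[\zeta]$-valued Hermitian form of signature $(1,8)$. The line $\C\omega$ is positive, and its orthogonal complement consists of the antiholomorphic classes.
\item[(b)] Up to scalars, the $\Lambda$ form a $\Sigma_{10}$-equivariant local system on $\X^\circ$. The image of its monodromy $\theta$ is a lattice in $\mathrm{PU}(1,8)$.
\item[(c)] The period map $[\omega]$ is a local biholomorphism to the complex ball. The monodromy around $b=x_j$ is a reflection of order two in a primitive vector $\epsilon_j\in\Lambda$. The period map extends to a local biholomorphism on the local double cover branched along $b=x_j$, and it takes this divisor into $\epsilon_j^\perp$.
\item[(d)] The Dehn twist about a curve enclosing total weight $1/3$ or $2/3$ has image of order three.
\end{enumerate}
\end{fact}

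Let $\ell\equiv1\pmod3$ be a large prime, let $\lambda\in\Z[\zeta]$ have norm $\ell$, and set
\[
\Omega=\PP(\Lambda/\lambda\Lambda)\cong\PP^8(\mathbb F_\ell),\qquad d=|\Omega|.
\]
The action of $\theta$ on $\Omega$ defines a cover of $\X^\circ$. Let $p:\Y\to\X$ be the normalization of $\X$ in this cover. It is branched only along the ten disjoint sections, so $\Y\to\M$ is smooth. It is also $\Sigma_{10}$-equivariant.

The fibers $Y$ are connected when $\ell$ is large. Indeed, let $F=\langle g_1,\dots,g_{10}\mid g_1\cdots g_{10}\rangle$ be the fundamental group of a fiber of $\X^\circ\to\M$. Then $\theta(F)$ is a nontrivial normal subgroup of a lattice, so it is Zariski dense. Its commutator subgroup lifts to a Zariski dense subgroup of $\mathrm{SU}(\Lambda)$. By strong approximation \cite{MVW}, this subgroup surjects onto $\mathrm{SL}_9(\mathbb F_\ell)$, which is transitive on $\Omega$.

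Along $b=x_j$, the point $[\epsilon_j]\in\Omega$ is fixed by the local monodromy. It defines a section $y_j$ of $\Y$ over $x_j$, along which $p$ is unramified.

\subsection{The multisection}
Let $H\to\M$ be the finite unramified cover parametrizing connected triple covers $h:T\to\PP^1$ which are simply branched at $x_1,\dots,x_{10}$. The curve $T$ has genus $3$. By Riemann--Roch, $h^*\OO(2)$ has a $4$-dimensional space of sections. So up to scale there is a unique nonzero section $t$ of trace zero. It generates the function field of $T$ over that of $\PP^1$, and it satisfies an equation $t^3+\alpha t+\beta=0$ with binary forms $\alpha,\beta$ of degrees $4$ and $6$. The discriminant of this equation has degree $12$. It is the product of the branch form of $h$ and a square. After scaling,
\begin{equation}\label{eq:disc}
4\alpha^3+27\beta^2=(z-b)^2\prod_{j=1}^{10}(z-x_j)
\end{equation}
for a unique point $b\in\PP^1$. This defines a $\Sigma_{10}$-equivariant morphism $b:H\to\X$ over $\M$.

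On no component of $H$ is $b$ identically equal to some $x_j$. To see this, note that the cubes of the half twists fix every tuple of transpositions in $\Sigma_3$. So each component is preserved by $\Sigma_{10}$, and $b=x_j$ for one $j$ would imply $b=x_j$ for all $j$.

By \eqref{eq:disc}, over a dense open set $H^\circ\subset H$ we have a family of morphisms
\[
Z_{x,b}\to\mathcal E=\{4u^3+27v^2=1\},\qquad(z,w)\mapsto(\alpha/w^2,\beta/w^3).
\]
They are nonconstant, since the right side of \eqref{eq:disc} is neither a square nor a cube. The automorphism $w\mapsto\zeta w$ multiplies the pullback of $du/v$ by $\zeta$. The complex conjugate of this pullback is thus an antiholomorphic class in $\Lambda\otimes\C$. It comes from the cohomology of the fixed elliptic curve $\mathcal E$, so the line it spans is defined over $\Z[\zeta]$ and is locally constant on $H^\circ$. Let $\gamma\in\Lambda$ be a primitive vector on this line. Then
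\[
\langle\omega,\gamma\rangle=0,
\]
and $\langle\gamma,\gamma\rangle$ is constant on each component of $H^\circ$.

The point $[\gamma]\in\Omega$ lifts $b$ to a map $H^\circ\to\Y$. Since $p$ is finite and $H$ is smooth, this extends to a morphism $s:H\to\Y$. Set
\[
Q=s(H)\cup y_1\cup\dots\cup y_{10}.
\]

\begin{lemma}\label{lem:etale}
If $\ell$ is large, then $Q\to\M$ is an unramified cover.
\end{lemma}

\begin{proof}
Locally $Q$ is a finite union of graphs of holomorphic sections. We must show that two such graphs which meet are equal near the meeting point.

Let the meeting point lie over $(x,b)\in\X$. Let $O$ be a small neighborhood of $(x,b)$ if $b\notin X$, and the local double cover of one if $b=x_j$. By Fact \ref{fact:DM}(c), the lattice $\Lambda$ is trivial over $O$ and $[\omega]$ embeds $O$ in the ball. Locally, $\Y$ is $O\times\Omega$ or its quotient by the reflection. Each of our graphs is the image of a hypersurface contained in
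\[
\{\langle\omega,\gamma\rangle=0\}\times\{[\gamma]\},
\]
where $\gamma$ is either a vector constructed above or some $\epsilon_j$. This set is a smooth hypersurface, so the containment is locally an equality. There is a constant $c$, independent of $\ell$, with $|\langle\gamma,\gamma\rangle|\le c$ for all these vectors.

Let the two graphs correspond to $\gamma$ and $\gamma'$. After applying the reflection if needed, we may assume that $[\gamma]=[\gamma']$ in $\Omega$. Both vectors are orthogonal to the value of $\omega$ at the center of $O$, so they lie in a negative definite subspace. Their Gram determinant is therefore an integer between $0$ and $c^2$. Since $\gamma'\in\Z[\zeta]\gamma+\lambda\Lambda$, it is divisible by $\ell$. If $\ell>c^2$, it is zero. Then $\gamma$ and $\gamma'$ are proportional and the graphs agree.
\end{proof}

Thus $(\Y,Q)$ is a $\Sigma_{10}$-equivariant family over $\M$. Let $S=Y-Q$, and let
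\[
\rho:\Mod(S_{0,10})\to\Mod(S)
\]
be the monodromy.

\subsection{Injectivity}
The next argument uses Dehornoy's ordering of the braid group, in the way introduced by Shpilrain \cite{Shpilrain}.

\begin{lemma}\label{lem:inj}
The homomorphism $\rho$ is injective.
\end{lemma}

\begin{proof}
Fill in the punctures $s(H)$. The resulting homomorphism to $\Mod(Y-\{y_1,\dots,y_{10}\})$ is induced by $p$, and it is enough to show that it is injective. The group $\Mod(S_{0,10})$ has no nontrivial finite normal subgroup. So we may restrict to the stabilizer of $x_{10}$, which is $B_9$ modulo its center.

Remove a disk about $x_{10}$ and its lift about $y_{10}$. We obtain a surface $S_1$ with one boundary component and with punctures $y_1,\dots,y_9$. Lifting braids gives a homomorphism $B_9\to\Mod(S_1)$. The kernel of the map which caps the boundary with a punctured disk is central. So it suffices to show that $B_9\to\Mod(S_1)$ is injective.

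Base $F$ at a point of the boundary. As a point-push, $g_{10}g_1$ is $T_aT_{a'}^{-1}$, where $a,a'$ are disjoint curves enclosing the weights $1/3$ and $2/3$ in some order. By Fact \ref{fact:DM}(d), the order of $\theta(g_{10}g_1)$ divides three. The involutions $\theta(g_1)$ and $\theta(g_{10})$ are therefore conjugate in the group they generate. Choose a conjugate $c$ of $g_1$ in $\langle g_1,g_{10}\rangle$ with $\theta(c)=\theta(g_{10})$. It lifts to a loop $\tilde c\in\pi_1(S_1)$, based on the boundary, which goes once around $y_1$. The generators $\sigma_2,\dots,\sigma_8$ fix $g_1$ and $g_{10}$, so they fix $\tilde c$. The generator $\sigma_1$ takes $\tilde c$ to a loop around $y_2$, so it does not fix $\tilde c$.

The group $\Mod(S_1)$ preserves a linear order on the set $\pi_1(S_1)$; see \cite{SW}. Reversing the order if needed, assume that $\sigma_1(\tilde c)>\tilde c$. Then any word in which $\sigma_1$ occurs and $\sigma_1^{-1}$ does not takes $\tilde c$ to a strictly larger element. By Dehornoy's theorem \cite{Dehornoy}, every nontrivial braid is conjugate to such a word or to the inverse of one. So every nontrivial braid acts nontrivially.
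\end{proof}

We now pass to a closed surface. Put $x_{10}$ at infinity. Over $\Conf_9(\C)$, the family $\Y-Q$ has a tangential base point at $y_{10}$. Hence the mod $2$ homology covers of its fibers form a family over $\Conf_9(\C)$. Filling in their punctures gives closed surfaces $S'$, regular covers $S'\to Y$ branched over every point of $Q$, and a monodromy homomorphism
\[
\rho':B_9\to\Mod(S').
\]
The kernel of $\rho'$ is central, by Lemma \ref{lem:inj} and the Birman--Hilden theorem \cite{BH}. On a finite cover of $\M$, it is the monodromy of a family which maps to $\Y$.

\subsection{The covering structure is unique}

\begin{lemma}\label{lem:unique}
Let $\ell$ be large. Let $p':\Y'\to\X$ be a covering family over a finite cover of $\M$, and let $q:\Y'\to\Y$ be a morphism over $\M$ which is finite on fibers. Then $p'=p\circ q$.
\end{lemma}

\begin{proof}
Regard $\Y$ and $\Y'$ as families without marked points, and let $\chi_0,\tau_0$ be the invariants of $\Y$. Each $g_j$ acts on $\Omega$ as an involution with $O(d/\ell)$ fixed points. By Lemma \ref{lem:cover}(a),
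\[
\chi_0=3d+O(d/\ell),\qquad\chi_0\tau_0\ge35d-20d-O(d/\ell).
\]
So $\tau_0\ge5-o(1)$ as $\ell\to\infty$. By Lemma \ref{lem:hodge}, the curve $Y$ has at most $(1+o(1))d$ points of height at most $1$.

Let $d'$ and $k$ be the degrees of $p'$ and $q$ on fibers. The Riemann--Hurwitz formula gives $8d'\ge2g(Y')-2\ge k\chi_0$. So the set $q(p'^{-1}(\infty))$ has at least $\chi_0/8=(3/8+o(1))d$ points. For a general plane $\Pi$, the map $q$ is unramified at the points of $p'^{-1}(\infty)$. By Lemma \ref{lem:cover}(b), their images have height at most $1$. So do the $d$ points of $p^{-1}(\infty)$. The two sets must therefore intersect.

As $\Pi$ varies, $\infty$ ranges over the general points of $\X$. Hence the closed set $\{p'=p\circ q\}$ dominates $\X$. It is then all of the irreducible variety $\Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use $\rho$ and $\rho'$. Their kernels were determined above. Both are monodromies of families with $\tau>0$, since $\tau_0>0$. These families are not isotrivial, so the monodromies are irreducible \cite[Theorem 1.2]{DPS}. They are not virtually cyclic, so they are non-elementary.

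Suppose that one of them is induced by a branched cover $p'$ on a subgroup of finite index. The cover $p'$ preserves orientation, since otherwise $\tau$ would be nonpositive. So it defines a covering family with the same monodromy as ours. A non-isotrivial holomorphic family is determined by its monodromy (see \cite{IS}, applied to general curves in the base). Thus the two families are isomorphic over a finite cover of $\M$.

By Lemma \ref{lem:unique}, we have $p'=p$ in the case of $\rho$, and $p'$ is the composition $S'\to Y\to\PP^1$ in the case of $\rho'$. On the general fiber, $p$ maps the points of $s(H)$ outside $X$. These points are punctures of $S$ and branch points of $S'\to Y$. In both cases $r(p')>0$, which is a contradiction.
\end{proof}

\section{How Theorem \ref{main1} implies Corollary \ref{maincor}}

By Proposition \ref{prop:hol}, we may assume that $\rho$ is the monodromy of a family. Consider its test surface $W$. At $\binom n2$ of the punctures of the test curve, the monodromy is conjugate to $\rho(\sigma_1^2)$. The number $\delta$ of nodes in the fibers of $W$ therefore satisfies
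\[
\delta\ge m\,n(n-1)\,w(\rho).
\]
Let $\lambda_W$ be the degree of the Hodge bundle. Noether's formula gives $12\lambda_W=K^2+\delta$. The slope inequality of Cornalba--Harris \cite{CH} and Xiao \cite{Xiao} gives $K^2\ge\frac{4g-4}g\lambda_W$. Hence $\delta\le\frac{2g+1}{g-1}K^2$, and
\[
\tau=\frac{K^2}{m(2g-2)}\ge\frac{n(n-1)\,w(\rho)}{4g+2}>8.
\]
Theorem \ref{main1} now gives a branched cover $p$ carrying $\rho$, with
\[
\deg p+r(p)\le\frac{(4g-4)(4g+2)}{n(n-1)\,w(\rho)}<\frac{16g^2}{n(n-1)\,w(\rho)}.\qquad\qed
\]

\end{document}
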